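\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\Na{\nabla}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\mE{\mathcal{E}}
\def\mF{\mathcal{F}}
\def\mK{\mathcal{K}}
\def\mM{\mathcal{M}}
\def\bg{\bar g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Integral Dihedral Rigidity for Polyhedral Initial Data Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quasi-local energy of a polyhedron, including its dihedral angle term, is non-negative. Suppose that an initial data set satisfies the dominant energy condition, and that its faces are weakly untrapped and isometric to those of a convex Euclidean polytope. Then the total excess of its dihedral angles is at least the integral of the length of the mean curvature vector, with equality only for graphs in Minkowski space. Hence, for such faces, one integral inequality can replace the pointwise angle hypothesis of dihedral rigidity. This holds for all convex polytopes in all dimensions $n\ge3$, with no spin assumption. In dimension 3 we also treat curved faces, provided that the boundary is non-negatively curved in the sense of Alexandrov.
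\end{abstract}

\maketitle

\section{Introduction}
Gromov's dihedral rigidity conjecture (\cite{Gro}) describes non-negative scalar curvature through the angles of mean convex polyhedra. After the work of Li (\cite{Li0},\cite{Li1}), Wang, Xie and Yu (\cite{WXY}), Brendle (\cite{Br}) and Bi (\cite{Bi}), it is known in the following form.

\begin{thm}[Wang--Xie, \cite{WX} Theorem 1.3]\label{WX}
Let $(M^n,g)$ be a compact connected oriented polyhedral manifold with a polyhedral map of non-zero degree to a convex polytope $P\subset\R^n$. Suppose that $R_g\ge0$, that the faces are weakly mean convex, and that the dihedral angles nowhere exceed those of $P$. Then $(M,g)$ is a convex Euclidean polytope.
\end{thm}

Tsang (\cite{T}) proved a spacetime version for 3 dimensional cubes. Other polytopes were treated with spinors in \cite{BBCH} and \cite{CW}. In all of these results, the dihedral angle $\alpha$ is compared with the Euclidean angle $\bar\alpha$ at every point of the edges $\mE$.

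The gravitational Hamiltonian involves only the integral of $\alpha-\bar\alpha$. Miao and Piubello (\cite{MP}) showed that $\int_\mE(\alpha-\bar\alpha)-\int_\mF H$, where $\mF$ denotes the faces, tends to a multiple of the ADM energy along large polyhedra. In \cite{T} Section 5, this is used to interpret the angle excess as a localised mass, whose limit at infinity is non-negative. One would like to know whether this mass is non-negative on a \emph{finite} polyhedron.

Some condition on the intrinsic geometry of the boundary is needed. If the side faces of a Euclidean unit cube are tilted inwards by a small angle $t$, the resulting frustum has $H=0$ and $\int_\mE(\alpha-\pi/2)=-4t^2+O(t^3)$. For a smooth boundary, the standard condition is that it be isometric to a strictly convex Euclidean hypersurface. Positivity is then due to Shi and Tam (\cite{ST}) in the time-symmetric case, and to Liu and Yau (\cite{LY}) for 3 dimensional initial data sets. See \cite{AKY} for $n\le7$ and \cite{Chow} for spin manifolds. We prove the polyhedral statement. Definitions are given in Section \ref{Prelim}.

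\begin{thm}\label{main}
Let $P\subset\R^n$, $n\ge3$, be a convex polytope. Let $(M^n,g,k)$ be an initial data set of type $P$ such that
\begin{enumerate}
\item the dominant energy condition holds,
\item the faces are weakly untrapped,
\item $g$ and $g_{Euc}$ induce the same metric on each face.
\end{enumerate}
Then
\begin{equation}\label{mainineq}
\int_\mE(\alpha-\bar\alpha)\ \ge\ \int_\mF\sqrt{H^2-(\tr_Fk)^2}.
\end{equation}
Equality holds if and only if $(M,g,k)$ is a spacelike graph over $P$ in Minkowski space with boundary $\{0\}\times\p P$.
\end{thm}

\begin{cor}[Integral dihedral rigidity]
Under the assumptions of Theorem \ref{main}, if $\int_\mE\alpha\le\int_\mE\bar\alpha$, then $(M,g,k)$ is a spacelike graph over $P$ in Minkowski space.
\end{cor}

In dimension 3 the faces need not be flat. Along an edge $F_i\cap F_j$, let $\kappa_i$ be the geodesic curvature of the edge in $F_i$, counted positively when $F_i$ is convex. If the faces have non-negative Gauss curvature and $\kappa_i+\kappa_j\ge0$, then $\p M$ is isometric to the surface of a compact convex set $\mK\subset\R^3$, which is unique up to congruence (Alexandrov \cite{Al}, Pogorelov \cite{Po}). The surface of a planar $\mK$ means its double.

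\begin{thm}\label{main3}
Let $(M^3,g,k)$ be an initial data set of type $P$ such that
\begin{enumerate}
\item the dominant energy condition holds,
\item the faces are weakly untrapped,
\item the faces have non-negative Gauss curvature, and $\kappa_i+\kappa_j\ge0$ along the edges.
\end{enumerate}
Let $w(\mK)$ be the mean width of $\mK$. Then
\begin{equation}\label{mainineq3}
\int_\mF\sqrt{H^2-(\tr_Fk)^2}+\int_\mE(\pi-\alpha)\ \le\ 4\pi\,w(\mK).
\end{equation}
If equality holds, then there is a flat metric $\bg$ on $M$ such that $(M,g,k)$ is a spacelike graph in $(\R\times M,-dt^2+\bg)$ with boundary $\{0\}\times\p M$.
\end{thm}

For example, Theorem \ref{main3} applies to convex polyhedra in the round sphere. It also applies to all small dominant energy perturbations of a convex Euclidean polyhedral domain with strictly convex faces.

\begin{rem}
These results neither contain Theorem \ref{WX} nor follow from it. They drop the pointwise condition on the angles and impose one on the face metrics. We do not treat curved faces when $n\ge4$. In the equality case of Theorem \ref{main3}, we do not identify $(M,\bg)$ with $\mK$.
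\end{rem}

Here is an outline of the proof. We round off the edges at a scale $\eps$ and correct the boundary metric. This violates conditions (1) and (2), and when $P$ itself is the model there is no strict inequality to absorb the errors. The only surplus is the large mean curvature of the rounded edges, whose capacity tends to zero. However, the capacity decays like $1/|\log\eps|$, while the errors decay like a power of $\eps$. We construct a vector field $X$ which carries a small part of the surplus from one edge to the rest of $M$, and we insert it in Jang's equation as a drift. An integral formula for this equation reduces the inequalities to the positive energy theorem. In the equality case the faces may be marginally trapped, so they give no uniform barriers. Instead, we use the integral formula to control a function on the Jang graph divided by the square root of the area element. This rules out blow-up without any regularity theory for minimal hypersurfaces.

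Section \ref{Prelim} contains definitions and a spectral form of the Shi--Tam inequality. The integral formula is proved in Section \ref{Formula}, and the edges are rounded in Section \ref{Rounding}. The inequalities are proved in Section \ref{Positivity} and the equality cases in Section \ref{Rigidity}. Jang's equation with drift is solved in Appendix \ref{App}.

\section{Preliminaries}\label{Prelim}
Let $P=\{\ell_1\ge0,\dots,\ell_N\ge0\}\subset\R^n$ be a compact convex polytope with an interior point $x_0$. The $\ell_i$ are affine with unit gradient, and none is redundant. The \emph{faces} are $F_i=P\cap\{\ell_i=0\}$, and the \emph{edges} are the faces of codimension 2. Their unions are $\mF$ and $\mE$.

\begin{defn}
An initial data set $(M,g,k)$ is of type $P$ if $M$ is compact, connected and oriented, a neighbourhood of $\p M$ (the collar) is identified with a neighbourhood of $\p P$ in $P$, and the metric $g$ and the symmetric 2-tensor $k$ are smooth up to $\p M$.
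\end{defn}

The topology of $M$ away from the collar is arbitrary. We write $\nu$, $\Pi$ and $H$ for the outward unit normal, the second fundamental form and the mean curvature of the boundary. Integrals are taken with respect to the induced measures.

\begin{defn}
Let $\mu=\frac12(R_g+(\tr_gk)^2-|k|^2)$ and $J=\dv_g(k-(\tr_gk)g)$. The dominant energy condition is $\mu\ge|J|$. A face $F$ is weakly untrapped if $H\ge|\tr_Fk|$ on $F$.
\end{defn}

The boundary dominant energy condition of \cite{T} implies that the faces are weakly untrapped. For a vector field $X$ we put
\begin{equation}\label{eb}
\begin{split}
e(X)&=\mu-|J|-\dv X-|k||X|-\tfrac12|X|^2,\\
b(X)&=\sqrt{(H+\la X,\nu\ra)^2-(\tr_{\p}k)^2},
\end{split}
\end{equation}
where $\tr_\p$ is the trace along the boundary. We use $b(X)$ only where $H+\la X,\nu\ra\ge|\tr_\p k|$.

\subsection{Hamiltonian formulation}
For a smooth convex body $\mK\subset\R^n$, let $\mM(\mK)$ be the integral of the mean curvature of $\p\mK$. This is a multiple of a quermassintegral, so it extends to a Hausdorff continuous function of compact convex sets (\cite{Sch}). We have $\mM(P)=\int_\mE(\pi-\bar\alpha)$, and $\mM(\mK)=4\pi w(\mK)$ when $n=3$. Put
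\[
I(X)=\int_\mF b(X)+\int_\mE(\pi-\alpha).
\]
Both \eqref{mainineq} and \eqref{mainineq3} then say that $I(0)\le\mM(\mK)$, with $\mK=P$ in the first case. The difference $\mM(\mK)-I(0)$ is, up to normalisation, the Liu--Yau energy with a corner term of Hayward's type (\cite{Hay}). It depends only on the position of $\p M$ in spacetime, since $b(0)$ is the length of the mean curvature vector and $\alpha$ is the angle between the conormals of two faces.

\subsection{A spectral Shi--Tam inequality}
We use three known results.
\begin{enumerate}
\item[(A)] A complete asymptotically flat initial data set of dimension $n\ge3$ which satisfies the dominant energy condition has non-negative ADM energy (\cite{BW}, \cite{HKLZ} Theorem 1.2).
\item[(B)] Let $\mK$ be smooth and strictly convex, and let $b>0$ be a smooth function on $\p\mK$. The exterior of $\mK$ carries a scalar flat, asymptotically flat metric in which $\p\mK$ has its Euclidean induced metric and has mean curvature $b$. Its energy is at most a positive multiple of $\mM(\mK)-\int b$ (\cite{ST} Theorem 2.1 and Lemma 4.2).
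\item[(C)] Suppose that two metrics are glued along isometric closed hypersurfaces, with mean curvatures $H_-$ inside and $H_+$ outside. The result is a uniform limit of smooth metrics which differ from it only in a shrinking neighbourhood of the interface. There, the scalar curvature is $O(1)$ plus $2(H_--H_+)$ times an approximate identity in the normal variable (\cite{M} Section 3).
\end{enumerate}

\begin{lma}\label{spectral}
Let $(\Omega^n,\bg)$ be compact, connected and oriented, with boundary $\Sigma$ isometric to the boundary of a smooth strictly convex body $\mK$. Let $b>0$ be smooth on $\Sigma$, with $\int_\Sigma b>\mM(\mK)$. Let $\omega\ge0$ be smooth on $\Omega$ and zero near $\Sigma$, and put $\Psi=(n-1)^2\omega^2-2(n-1)|d\omega|$. Then there is a non-zero $\varphi\ge0$ in $H^1(\Omega)$ with
\[
Q(\varphi):=\int_\Omega4|d\varphi|^2+(\bar R+\Psi)\varphi^2+2\int_\Sigma(\bar H-b)\varphi^2\le0 .
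\]
\end{lma}

\begin{proof}
Otherwise the first eigenvalue of $Q$ is positive, so $Q(\varphi)\ge c\|\varphi\|_{H^1}^2$. Attach the exterior given by (B), which has negative energy. Smooth the result by (C) to obtain $(M',g')$, and choose a smooth compactly supported $\Psi'\le\Psi$ uniformly close to $\Psi$. Let
\[
Q'(\varphi)=\int_{M'}4|d\varphi|^2+(R_{g'}+\Psi')\varphi^2 .
\]
By (C) and the trace inequality, $Q'(\varphi)$ differs from $Q(\varphi)+4\int_{M'\setminus\Omega}|d\varphi|^2$ by an arbitrarily small multiple of $\|\varphi\|^2_{H^1(\Omega')}$, where $\Omega'$ is a fixed compact neighbourhood of $\Omega$. So we can assume that $Q'(\varphi)\ge c(\int_{M'}|d\varphi|^2+\int_{\Omega'}\varphi^2)$.

Minimising $Q'$ among functions which tend to 1 at infinity gives $w>0$ with
\[
-4\Delta w+(R_{g'}+\Psi')w=0,\qquad w=1+A|x|^{2-n}+o(|x|^{2-n}).
\]
Since $0\le Q'(w)=-4(n-2)|\mathbb S^{n-1}|A$, we have $A\le0$. Hence
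\[
\tilde g=w^{\frac4{n-1}}g',\qquad \tilde k=\omega\,w^{-\frac2{n-1}}\,\tilde g
\]
is an asymptotically flat initial data set with negative energy. With $t=|d\log w|$, the formula for a conformal change gives
\begin{align*}
2w^{\frac4{n-1}}(\tilde\mu-|\tilde J|)
&\ge R_{g'}-4\frac{\Delta w}w+\frac{4t^2}{n-1}+n(n-1)\omega^2-2(n-1)|d\omega|-4\omega t\\
&\ge\Psi-\Psi'\ge0 .
\end{align*}
This contradicts (A).
\end{proof}

\section{Integral Formulae}\label{Formula}
In this section $(\Omega,g,k)$ is a compact connected oriented initial data set with smooth boundary $\Sigma$, and $X$ is a smooth vector field with
\begin{equation}\label{strict}
H+\la X,\nu\ra>|\tr_\Sigma k|\quad\text{on }\Sigma .
\end{equation}
For a function $u$ we put
\[
W=\sqrt{1+|du|^2},\quad v=\frac{\Na u}W,\quad h=\frac{\Na^2u}W,\quad \bg=g+du^2,\quad \xi=(h-k)(v,\cdot).
\]
Bars refer to $\bg$, and $X^\flat$ is the dual of $X$ with respect to $g$. We have
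\begin{equation}\label{basic}
\bg^{-1}=g^{-1}-v\otimes v,\qquad d\log W=h(v,\cdot),\qquad \Na v^\flat=h-h(v,\cdot)\otimes v^\flat .
\end{equation}
For $\tau\in(0,1)$ we consider Jang's equation with drift,
\begin{equation}\label{Jang}
\mathcal J(u):=\tr_{\bg}(h-k)+\la X,v\ra=\tau u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Sigma .
\end{equation}
The next lemma is proved in Appendix \ref{App}.

\begin{lma}\label{exist}
Problem \eqref{Jang} has a smooth solution, and $|u|\le1$ on a neighbourhood of $\Sigma$ which is independent of $\tau$. If $|u|\le L$ on an interior coordinate ball, then $W$ is bounded on each smaller ball in terms of $L$, the two balls, and local bounds for $g^{\pm1}$ in $C^2$ and for $k$, $X$ in $C^1$.
\end{lma}

\begin{lma}\label{formula}
Let $u$ solve \eqref{Jang}. For $\varphi\in H^1(\Omega)$, put
\[
D(\varphi)=\int_\Omega\Big(|2d\varphi+\varphi(\xi-X^\flat)|_{\bg}^2+\big(|h-k|_{\bg}^2+|\xi|_{\bg}^2\big)\varphi^2\Big)d\bar V .
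\]
Then
\begin{multline*}
\int_\Omega\big(4|d\varphi|_{\bg}^2+\bar R\varphi^2\big)d\bar V+2\int_\Sigma(\bar H-b(X))\varphi^2\\
\ge D(\varphi)+2\int_\Omega\big(e(X)+\tau u\tr_gk\big)\varphi^2\,d\bar V .
\end{multline*}
\end{lma}

\begin{proof}
Let $\Theta=\tr_{\bg}(h-k)$. For every function $u$, the Schoen--Yau identity (\cite{SY}; see also \cite{Chow} (2.6)) reads
\begin{equation}\label{SY}
\bar R=2(\mu-J(v))+|h-k|_{\bg}^2+2|\xi|_{\bg}^2-2\dv_{\bg}\xi+2v(\Theta)+\Theta^2+2\Theta\tr_gk .
\end{equation}
Here $\Theta=\tau u-\la X,v\ra$. By \eqref{basic} and $\bar\Na=\Na+h\otimes v$,
\begin{align*}
v\la X,v\ra&=\la\Na_vX,v\ra+\la\xi,X^\flat\ra_{\bg}+k(v,X)-k(v,v)\la X,v\ra,\\
\dv_{\bg}X^\flat&=\dv X-\la\Na_vX,v\ra-(\Theta+\tr_{\bg}k)\la X,v\ra .
\end{align*}
Let $\zeta=\xi-X^\flat$. Substituting in \eqref{SY} and using $|X^\flat|_{\bg}^2+\la X,v\ra^2=|X|^2$, we get
\begin{align*}
\bar R={}&2\big(\mu-J(v)-\dv X-k(v,X)\big)-|X|^2+|h-k|_{\bg}^2+|\xi|_{\bg}^2\\
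&+|\zeta|_{\bg}^2-2\dv_{\bg}\zeta+2\tau v(u)+\tau^2u^2+2\tau u\tr_gk .
\end{align*}
Note that $v(u)\ge0$. We multiply by $\varphi^2$ and integrate the divergence by parts. It remains to show that $\bar H-\zeta(\bar\nu)\ge b(X)$.

On $\Sigma$ we have $\Na u=u_\nu\nu$, $\bar\nu=\nu/W$, $\bar H=H/W$ and $\tr_\Sigma h=u_\nu H/W$. Hence \eqref{Jang} gives
\[
\xi(\bar\nu)=\frac{u_\nu}{W^2}(h-k)(\nu,\nu)=u_\nu\tr_\Sigma k-(H+\la X,\nu\ra)\frac{u_\nu^2}W .
\]
Since $W^2-u_\nu^2=1$, it follows that
\begin{equation}\label{bdry}
\bar H-\zeta(\bar\nu)=(H+\la X,\nu\ra)W-u_\nu\tr_\Sigma k\ge b(X).\qedhere
\end{equation}
\end{proof}

The term $\tau u\tr_gk$ is removed by shielding, as in \cite{BW}. Our shielding function is adapted from \cite{Chow} (2.4).

\begin{prop}\label{smooth}
Suppose that $\Sigma$ is isometric to the boundary of a smooth strictly convex body $\mK$, and that $\int_\Sigma b(X)>\mM(\mK)$. Let $\eta>0$. Then for all small $\tau$ there is a non-zero $\varphi\ge0$ with
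\[
D(\varphi)+\int_\Omega(2e(X)-\eta)\varphi^2\,d\bar V\le0 .
\]
In particular, $e(X)$ is not everywhere positive.
\end{prop}

\begin{proof}
Let $L=\max|\tr_gk|$ and $\omega_0=(L\tau\sqrt{1+u^2}+\tau^{2/3})^{1/2}$. Since $|du|_{\bg}\le1$, we have $|d\omega_0|_{\bg}\le L\tau^{2/3}$. Let $\omega=\chi\omega_0$, where $\chi$ is a fixed cut-off which vanishes near $\Sigma$ and equals 1 outside the neighbourhood in Lemma \ref{exist}. In that neighbourhood $\omega_0=O(\tau^{1/3})$. Hence $\Psi+2\tau u\tr_gk\ge-C\tau^{1/3}$ on $\Omega$. Now combine Lemmas \ref{spectral} and \ref{formula}.
\end{proof}

\section{Rounding the Edges}\label{Rounding}
Let $(M,g,k)$ be of type $P$. In the collar, let $d$ be the Euclidean distance to $\mE$. It is comparable to the second smallest of the $\ell_i$. We extend $d$ to a positive continuous function on $M\setminus\mE$. Positive constants $c,C$ are independent of $\eps$. We write $T=O_*(B)$ if $|\Na^jT|\le CBd^{-j}$ for $j=0,1,2$.

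Smoothing of polyhedra goes back to \cite{Gro} and \cite{Br}. As in \cite{WX}, we use a regularised minimum. Let $m$ be the convolution of $\min(t_1,\dots,t_N)$, in each variable, with an even mollifier which is positive exactly on $(-1,1)$. Let $\Omega_\eps\subset M$ be obtained by removing the part of the collar where $m(\ell_1/\eps,\dots,\ell_N/\eps)<0$, and let $\Sigma_\eps=\p\Omega_\eps$. The function $m$ is concave and satisfies $\min t-1\le m\le\min t$. Its partial derivatives $p_i$ are non-negative with sum 1, and $p_i=0$ if $t_i\ge\min t+2$. Also $m<0$ if two of the $t_i$ are below a small positive constant. For small $\eps$, these facts give the following properties.

\begin{enumerate}
\item[(P1)] $\Sigma_\eps$ is a smooth convex hypersurface in $\R^n$. Its inward conormal is $\sum p_i\,d\ell_i$, where only indices with $\ell_i\le3\eps$ occur. This covector has length at least $c$, as one sees by evaluating it on $x_0-x$.
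\item[(P2)] We have $d\ge c\eps$ on $\Omega_\eps$, and $\Sigma_\eps$ coincides with $\p P$ outside the \emph{rounded part} $\{d\le C\eps\}$. Around each of its points, $\Sigma_\eps$ has uniformly bounded geometry at the scale $d$.
\item[(P3)] With respect to $g$, we have $\Pi=\Pi'+O(1)$ with $0\le\Pi'\le C/\eps$.
\end{enumerate}

Let $E=F_i\cap F_j$ be an edge. Write $x=y+z$, where $y$ lies in the affine span of $E$ and $z$ is Euclidean orthogonal to it. For $y\in E$, let $r(y)$ be the Euclidean distance to $\p E$. The functions $\ell_l$ with $l\ne i,j$ are at least $c\,r(y)$ at $y$. Hence, for fixed small $c_0$ and large $\Lambda$, the hypersurface $\Sigma_\eps$ has the charts
\begin{equation}\label{chart}
(s,y)\mapsto y+\eps\,\Gamma(s/\eps),\qquad r(y)\ge\Lambda\eps,\quad|s|\le2c_0r(y),
\end{equation}
which are disjoint for different edges. Here $\Gamma(t)$ is a fixed convex plane curve of unit speed, which runs along the two faces for $|t|\ge C$. The point $\Gamma(0)$ is on the bisector, and the curvature is positive there. We call the region $\{r\ge2\Lambda\eps,\ |s|\le C\eps\}$ the \emph{strip} of $E$. The rest of the rounded part lies within $C\eps$ of the faces of codimension 3 and has area $O(\eps^2)$.

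Let $\nu(t,y)$ be the unit normal of the cylinder $\Gamma\times E$ in the constant metric $g(y)$. It rotates in the plane orthogonal to $E$, from the normal of $F_i$ to that of $F_j$, with some angular speed $\vartheta(t,y)\ge0$. Freezing the metric at $y$, we see that on the strip
\begin{equation}\label{turn}
H\,d\mathrm{vol}_{\Sigma_\eps}=\big(\eps^{-1}\vartheta(s/\eps,y)+O(1)\big)\,ds\,d\mathrm{vol}_E,\qquad\int\vartheta\,dt=\pi-\alpha(y),
\end{equation}
and $\vartheta(0,y)>0$. Let $\gamma_\eps$ be the metric induced by $g$ on $\Sigma_\eps$.

\begin{defn}\label{ref}
A compact convex set $\mK\subset\R^n$ is a reference for $(M,g)$ if there are $\beta\in(0,1]$, a sequence $\eps\to0$, smooth strictly convex bodies $\mK_\eps\to\mK$ and diffeomorphisms $\Phi_\eps:\Sigma_\eps\to\p\mK_\eps$ such that $\Phi_\eps^*g_{Euc}-\gamma_\eps=O_*(\eps^\beta)$.
\end{defn}

\begin{lma}\label{flat}
Assume condition (3) of Theorem \ref{main}. Then $g=g_{Euc}$ at every point of the faces of codimension 3, and $P$ is a reference for $(M,g)$.
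\end{lma}

\begin{proof}
At such a point, the quadratic form $g-g_{Euc}$ vanishes on three distinct hyperplanes, so it is zero. At $y\in E$, the two conormals are $g$-orthogonal to $E$. Hence in the chart \eqref{chart},
\[
\gamma_\eps=q(s/\eps,y)^2ds^2+dy^2+O_*(\eps),\qquad q(t,y)=|\Gamma'(t)|_{g(y)} .
\]
The smooth positive function $q$ equals 1 if $|t|\ge C$ or $y\in\p E$. So $S(t,y)=\int_0^t(q-1)$ and its $t$-derivatives are $O(r)$.

Choose a cut-off $\chi(s,y)$ supported in the chart, equal to 1 on $\{r\ge2\Lambda\eps,\ |s|\le c_0r\}$, with $|\Na^j\chi|\le Cr^{-j}$. Put
\[
\Phi(s,y)=\big(s+\eps\chi\,S(s/\eps,y),\,y\big),
\]
and let $\Phi$ be the identity outside the charts. Since $d\le Cr$ in each chart, the first component of $\Phi$ has differential $(1+\chi(q-1))ds+O_*(\eps)$. Thus $\Phi$ is a diffeomorphism of $\Sigma_\eps$. On the strips $\chi=1$, and on the rest of the rounded part both $q-1$ and $g-g_{Euc}$ are $O_*(\eps)$. Therefore $\Phi^*g_{Euc}-\gamma_\eps=O_*(\eps)$ on $\Sigma_\eps$. Finally, replace the convex target $\Sigma_\eps$ by a strictly convex hypersurface which is sufficiently close to it in $C^\infty$.
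\end{proof}

\begin{lma}\label{curved}
Assume condition (3) of Theorem \ref{main3}. Then $\mK$ is a reference for $(M,g)$.
\end{lma}

\begin{proof}
We make the Gauss curvature $K_\eps$ of $\gamma_\eps$ positive by a small conformal change. Outside the rounded part, $K_\eps\ge0$. By (P3) and the Gauss equation, $K_\eps\ge-C/\eps$ everywhere. On a strip, let $y$ be $g$-arclength on $E$ and let $T=\p_y$. The Gauss equation gives
\[
K_\eps\,d\mathrm{vol}=\big(\eps^{-1}A(s/\eps,y)+O(1)\big)\,ds\,dy,\qquad A=-\la\Na_TT,\nu(t,y)\ra\,\vartheta(t,y).
\]
The vector $-\int\nu\vartheta\,dt$ is the sum of the two unit conormals pointing from $E$ into the faces. So $\int A\,dt=\kappa_i+\kappa_j\ge0$, and we can write $A=A_0+\p_tA_1$ with $A_0\ge0$, where $A_0$ and $A_1$ are smooth and compactly supported in $t$.

Write $d\mathrm{vol}=a\,ds\,dy$. Let $V=a^{-1}A_1(s/\eps,y)\p_s$, cut off in $y$ where $\Lambda\eps\le r\le2\Lambda\eps$. This vector field is bounded and supported on a set of area $O(\eps)$. Let $G^+$ and $G^-$ be the positive and negative parts of $K_\eps-\dv V$. Then $G^-$ is $O(1)$ on the strips, $O(1/\eps)$ on the rest of the rounded part, and zero elsewhere. Also $G^+\le Cd^{-2}$. By the Gauss--Bonnet theorem, there is a constant $c_\eps=1+O(\eps)$ such that $G=c_\eps(G^++\eps)>0$ has integral $4\pi$. Then
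\[
G-K_\eps=-\dv V+G',\qquad \|V\|_{L^3}+\|G'\|_{L^{3/2}}\le C\eps^{1/3}.
\]
Moreover $|G-K_\eps|\le C\eps d^{-2}$ and $|\Na(G-K_\eps)|\le Cd^{-3}$. By interpolation, the $C^{0,1/2}$ norm of $G-K_\eps$ at the scale $d$ is at most $C\eps^{1/2}d^{-2}$. After a slight mollification, $G$ is smooth and has the same properties.

Solve $-\Delta\lambda=G-K_\eps$ with $\int\lambda=0$. The surfaces $(\Sigma_\eps,\gamma_\eps)$ are uniformly bi-Lipschitz to the round sphere. So Moser iteration gives $|\lambda|\le C\eps^{1/3}$, and Schauder estimates at the scale $d$ give $\lambda=O_*(\eps^{1/3})$. The metric $e^{2\lambda}\gamma_\eps$ has curvature $e^{-2\lambda}G>0$. By the solution of Weyl's problem (\cite{Ni}), it is the boundary metric of a smooth strictly convex body $\mK_\eps$.

These surfaces converge to $\p M$ as length spaces. Indeed, a path in $\p M$ which avoids the vertices and is transversal to the edges changes its length by $o(1)$ under the rounding. Conversely, divide a shortest path of $\gamma_\eps$ into arcs of a small length $\eta$. The arcs near the vertices have total length $O(\eta)$. Each other arc meets at most one strip. Replacing its part between the first and last visits by an arc of the edge adds at most $O(\eta^2+\eps)$ to its length. Now let $\eps\to0$ and then $\eta\to0$.

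After translations, a subsequence of the $\mK_\eps$ converges to a compact convex set. The intrinsic metrics of convex surfaces are continuous under this convergence (\cite{Al}). So the surface of the limit is isometric to $\p M$, and the limit is congruent to $\mK$.
\end{proof}

\section{Positivity of the Polyhedral Energy}\label{Positivity}
We first construct two vector fields.

\begin{lma}\label{Z}
Let $B$ be an open ball in the interior of $M$, and let $C_0>0$. There is a smooth vector field $Z$ on $M$ such that $-\dv Z-C_0|Z|\ge1$ on $M\setminus B$, and $d\ell_i(Z)\le-1$ near $F_i$ for each $i$.
\end{lma}

\begin{proof}
Take a Morse function $U$ which equals $|x-x_0|^2$ near $\p M$. Since $M$ is connected, we can move all its critical points into $B$ by a diffeomorphism supported in the interior. Choose a vector field $V$ which equals $x-x_0$ near $\p M$ and has $V(U)>0$ outside $B$. For large $L$, a large multiple of $e^{-LU}V$ has the required properties.
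\end{proof}

\begin{lma}\label{Y}
Let $a\in(0,1)$. There are $r_0>0$ and a smooth vector field $Y$ on $M\setminus\mE$ such that
\[
|Y|\le Cd^{a-1},\qquad-\dv Y\ge cd^{a-2}-C,
\]
and $d\ell_i(Y)\le-cd^{a-1}+C$ on $\{\ell_i\le r_0\}$ for each $i$.
\end{lma}

\begin{proof}
For an edge $E$, write $x=y+z$ as before, let $\rho=|z|$, and fix a relative interior point $y_E$ of $E$. Put
\[
Y_E=-\rho^{a-2}z+L\rho^{a-1}(y-y_E)+c_1\rho^{a-1}(x-x_0).
\]
The Euclidean divergence of $\rho^{a-2}z$ is $a\rho^{a-2}$, and $g$-divergences differ from Euclidean ones by $O(|Y_E|)$. So if $c_1>0$ is small, then $-\dv Y_E\ge c\rho^{a-2}-C$, with $C$ depending on $L$.

Suppose that $\ell_i\le r_0$ and $\rho\le r_0$, with $r_0$ small. Then $d\ell_i(x-x_0)\le-c$. If $E\subset F_i$, then $d\ell_i(z)=\ell_i\ge0$ and $d\ell_i(y-y_E)=0$. Otherwise $d\ell_i(y-y_E)\le2r_0-\ell_i(y_E)\le-c$. For large $L$, we get $d\ell_i(Y_E)\le-c\rho^{a-1}$ in both cases. Where $\rho\ge r_0$, the field $Y_E$ is bounded. The minimum of $\rho$ over all edges is comparable to $d$. So we can take $Y=\sum_EY_E$, cut off in the collar.
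\end{proof}

\begin{prop}\label{approx}
Let $\mK$ be a reference for $(M,g)$. Let $X_0$ be a smooth vector field with $|X_0|\le1$ and $H+\la X_0,\nu\ra\ge|\tr_Fk|$ on the faces. Put $\delta=|\log\eps|^{-2}$. For small $\eps$ there are a metric $g_\eps$ and a vector field $X_\eps$ on $\Omega_\eps$ with the following properties, where $e_\eps$ and $b_\eps$ denote \eqref{eb} for $(g_\eps,k)$.
\begin{enumerate}
\item $(\Sigma_\eps,g_\eps)$ is isometric to $\p\mK_\eps$. On compact subsets of $M\setminus\mE$, we have $g_\eps\to g$ in $C^2$ and $X_\eps\to X_0$ in $C^1$.
\item $e_\eps(X_\eps)\ge e(X_0)+\delta/2$.
\item Condition \eqref{strict} holds, and $\liminf\int_{\Sigma_\eps}b_\eps(X_\eps)\ge I(X_0)$.
\item There are an interior ball $B$ and a constant $C$, independent of $X_0$, $\eps$ and $\tau$, such that solutions of \eqref{Jang} for $(g_\eps,k,X_\eps)$ satisfy $|u|\le C$ on a fixed larger ball.
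\end{enumerate}
\end{prop}

\begin{proof}
By (P2) and a partition of unity at the scale $d$, the tensor $\Phi_\eps^*g_{Euc}-\gamma_\eps$ extends to $\Omega_\eps$ as a tensor of size $O_*(\eps^\beta)$. Adding it to $g$ defines $g_\eps$. We shall take $X_\eps=X_0+X_1+X_2+X_3$. For a fixed constant $C_0$,
\begin{equation}\label{split}
e_\eps(X_\eps)\ge e(X_0)-C_0\eps^\beta d^{-2}+\sum_{j=1}^3\mathcal G(X_j),
\end{equation}
where $\mathcal G(X)=-\dv_gX-C_0|X|-C_0|X|^2$. On $\Sigma_\eps$, replacing $g$ by $g_\eps$ changes $H$, $\la X_0,\nu\ra$ and $\tr_\Sigma k$ by $O(\eps^\beta/d)$.

\medskip
{\bf 1.} \emph{The errors near the edges.} Let $a=\beta/2$ and $X_1=\eps^{\beta/4}Y$. Since $d\ge c\eps$, we have $\eps^\beta\le C\eps^{\beta/2}d^a$. For small $\eps$, Lemma \ref{Y} and (P1) therefore give
\[
\mathcal G(X_1)\ge C_0\eps^\beta d^{-2}-C\eps^{\beta/4},\qquad \la X_1,\nu\ra\ge c\,\eps^{\beta/4}d^{a-1}-C\eps^{\beta/4}.
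\]
The term $\eps^{\beta/4}d^{a-1}$ dominates any fixed multiple of $\eps^\beta/d$. On the rounded part it also dominates any fixed constant. The remaining errors $C\eps^{\beta/4}$ are $o(\delta)$.

\medskip
{\bf 2.} \emph{The transfer from an edge.} Fix an edge $E$ and let $\rho=|z|$. Let $\theta(z/\rho,y)\ge0$ be a bump function, supported where $z/\rho$ is close to the bisecting direction and $y$ is close to $y_E$. For a small $\rho_1$, let $f_0(\rho)$ be smooth, positive on $[0,\rho_1)$ and zero afterwards, with $-f_0'\ge L_1f_0$. Put
\[
X_3=L_2\,\delta\,\theta\,f(\rho)\frac z{\rho^2},\qquad f(\rho)=f_0(\rho)\Big(1+\frac{\log\rho}{\log\eps}\Big).
\]
On $\Omega_\eps$ we have $f_0\le f\le3f_0$, so $|X_3|\le CL_2\delta/\rho$. The field $\theta z/\rho^2$ has zero Euclidean divergence. Hence
\[
-\dv X_3\ge\Big(cL_1-C+\frac c{\rho|\log\eps|}\Big)|X_3| .
\]
Fix $L_1$ large. Since $\delta|\log\eps|\to0$, for any fixed $L_2$ we have $\mathcal G(X_3)\ge|X_3|$ when $\eps$ is small.

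Choose a ball $B_1$ whose closure lies in $\{\rho>0,\ \theta f_0>0\}$. Let $X_2=\delta Z$, where $Z$ is given by Lemma \ref{Z} for $B_1$ and $C_0$. If $L_2$ is large, then $\mathcal G(X_2)+\mathcal G(X_3)\ge\delta-C\delta^2$ everywhere. With \eqref{split} and Step 1, this proves (2). Statement (1) is clear.

\medskip
{\bf 3.} \emph{The boundary.} We have $\la X_2,\nu\ra\ge c\delta$. Outside the rounded part, $X_3=0$ on $\Sigma_\eps$. By Step 1, both quantities $H+\la X,\nu\ra\pm\tr_\Sigma k$ are there strictly larger for $(g_\eps,X_\eps)$ than for $(g,X_0)$. So \eqref{strict} holds there, and $b_\eps(X_\eps)\ge b(X_0)$.

On the rounded part, let $H_g$ be the mean curvature for $g$. It is at least $-C$ by (P3). By Step 1, both quantities exceed $\max(H_g,0)+\la X_3,\nu\ra$. The support of $X_3$ meets $\Sigma_\eps$ only near the middle of a strip. There $H_g\ge c/\eps$ by \eqref{turn}, while $|X_3|\le C\delta/\eps$. So both quantities exceed $(1-C\delta)\max(H_g,0)$. This proves \eqref{strict}, and integrating \eqref{turn} proves the rest of (3).

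\medskip
{\bf 4.} \emph{A barrier at a vertex.} Let $p$ be a vertex of $P$ and let $\ell=\sum_{F_i\ni p}\ell_i$, so that $\ell\ge c|x-p|$ on $P$. For a large $A$, consider $\sigma=\ell-A|x-p|^2$ on $P\cap\{|x-p|\le c_2/A\}$. Fix $c_2$ small, independently of $A$. Then $|d\sigma-d\ell|\le2c_2$, and so
\[
\sigma\ge c_3|x-p|,\qquad c\le|d\sigma|\le C,\qquad d\sigma(Y)\le-cd^{a-1}+C .
\]
Also $X_3=0$ on this set. Let $\sigma_0=c_2c_3/A$ and $w=\log\frac{\sigma_0}{\sigma_0-\sigma}\ge0$ on $\{\sigma<\sigma_0\}$. With primes denoting derivatives in $\sigma$,
\[
\pm\mathcal J(\pm w)=\frac{w'}W\big(\tr_{\bg}\Na^2\sigma+d\sigma(X_\eps)\big)+\frac{w''|d\sigma|^2}{W^3}\mp\tr_{\bg}k .
\]
The last two terms are bounded, and $c\le w'/W\le C$. The bracket is at most
\[
-cA+C+C\eps^\beta/d-c\,\eps^{\beta/4}d^{a-1}\le-cA+C .
\]
So $\pm\mathcal J(\pm w)<0$ if $A$ is large. The maximum principle gives $|u|\le w$ on $\Omega_\eps\cap\{\sigma<\sigma_0\}$, which proves (4).
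\end{proof}

\begin{thm}\label{general}
Let $\mK$ and $X_0$ be as in Proposition \ref{approx}. If $e(X_0)\ge0$, then $I(X_0)\le\mM(\mK)$.
\end{thm}

\begin{proof}
We have $e_\eps(X_\eps)>0$. So $\int_{\Sigma_\eps}b_\eps(X_\eps)\le\mM(\mK_\eps)$ by Proposition \ref{smooth}. Let $\eps\to0$.
\end{proof}

Taking $X_0=0$ and using Lemmas \ref{flat} and \ref{curved}, we obtain \eqref{mainineq} and \eqref{mainineq3}.

\section{Integral Dihedral Rigidity}\label{Rigidity}
In this section we assume the hypotheses of Theorem \ref{main} or Theorem \ref{main3}, together with the equality $I(0)=\mM(\mK)$.

\subsection{Reduction to the time-symmetric case}
\begin{lma}\label{reduce}
There is $u\in C^\infty(M)$ with $u=0$ on $\p M$ and $\Na^2u=\sqrt{1+|du|^2}\,k$.
\end{lma}

\begin{proof}
Let $B$ be the ball in Proposition \ref{approx}(4). Let $Z$ be given by Lemma \ref{Z} for $B$ and $C_0=1+\max|k|$. For small $s>0$, we have $e(sZ)\ge-Cs\mathbf 1_B$ and $I(sZ)>I(0)=\mM(\mK)$. Take a sequence $s\to0$. For each $s$, apply Proposition \ref{approx} to $X_0=sZ$ with $\eps$ small, and then Proposition \ref{smooth} with $\eta=\delta$ and $\tau$ small. We obtain a sequence of solutions $u$ of \eqref{Jang} and non-zero functions $\varphi\ge0$ with
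\begin{equation}\label{small}
D(\varphi)\le Cs\int_B\varphi^2\,d\bar V .
\end{equation}
Along this sequence, $g_\eps\to g$ and $X_\eps\to0$ locally in $M\setminus\mE$. By Lemma \ref{exist}, $W$ is uniformly bounded on $B$.

Put $f=1/W$ and $\psi=\varphi\sqrt f$, and normalise so that $\int_B\psi^2=1$. Then $D(\varphi)\to0$ by \eqref{small}. By \eqref{basic}, $d\log f=-k(v,\cdot)-\xi$, and hence
\[
2d\psi+\psi\big(k(v,\cdot)-X_\eps^\flat\big)=\sqrt f\,\big(2d\varphi+\varphi(\xi-X_\eps^\flat)\big)-2\psi\xi .
\]
We have $d\bar V=W\,dV$, and the $g_\eps$-norm of a covariant $j$-tensor is at most $W^j$ times its $\bg$-norm. Therefore
\begin{equation}\label{L2}
2d\psi+\psi\big(k(v,\cdot)-X_\eps^\flat\big)\to0,\qquad\psi\xi\to0,\qquad\psi f(h-k)\to0
\end{equation}
in $L^2(\Omega_\eps,g_\eps)$. No bound for $W$ outside $B$ is needed for this.

We shall use the following fact. If $\phi\ge0$ is locally in $H^1$ on a connected domain and $|d\phi|\le C\phi$, then either $\phi\equiv0$, or $\phi>0$ and $|d\log\phi|\le C$. To see this, consider $\log(\phi+t)$ and let $t\to0$.

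Exhaust $M\setminus\mE$ by compact connected Lipschitz domains containing $B$. On each of them, $\psi$ is bounded in $L^2$. Otherwise, after rescaling, \eqref{L2} and Rellich's theorem would give a non-zero limit which satisfies $|d\phi|\le C\phi$ and vanishes on $B$. Now put $a=\psi f$ and $G=\arctan u$. By \eqref{basic} and \eqref{L2}, the following identities hold up to errors which tend to zero in $L^2$ on each of these domains:
\begin{align*}
2d\psi&=-\psi\,k(v,\cdot),\\
da&=f\,d\psi-a\,k(v,\cdot),\\
\Na(av^\flat)&=da\otimes v^\flat+a\big(k-k(v,\cdot)\otimes v^\flat\big),\\
d(aG)&=G\,da+\psi\cos^2G\;v^\flat .
\end{align*}
Since $f$, $v$ and $G$ are bounded, a subsequence of $(\psi,a,av,aG)$ converges weakly in $H^1$, strongly in $L^2$ and almost everywhere. The limits of $\psi$ and $a$ satisfy $|d\psi|\le C\psi$ and $|da|\le Ca$, and they are not identically zero on $B$. So they are positive. It follows that $f$, $v$ and $G$ converge almost everywhere, and we can pass to the limit in the four identities. The limits satisfy $f>0$, $f^2+|v|^2=1$ and
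\[
df=-f\,k(v,\cdot),\qquad\Na v^\flat=k-k(v,\cdot)\otimes v^\flat,\qquad f\,dG=\cos^2G\;v^\flat .
\]
By the first equation, $f\ge c>0$. We have $\cos G>0$ on $B$, and hence everywhere by the third equation. So $u=\tan G$ is finite, $\Na u=v/f$, $W=1/f$ and $\Na^2u=Wk$. The traces of $aG$ on the faces vanish, so $u=0$ there. Differentiating $\Na^2u=Wk$ shows that all derivatives of $u$ are bounded. Thus $u$ is smooth up to $\p M$.
\end{proof}

For this function, $\bg=g+du^2$ induces the same metrics on the faces as $g$. Along an edge $du=0$, because $u$ vanishes on two transversal faces. So the dihedral angles are also unchanged. Since $h=k$, formulae \eqref{SY} and \eqref{bdry} give $\bar R\ge0$ and $\bar H\ge b(0)$. Hence $(M,\bg,0)$ satisfies the same hypotheses, and equality holds for it too.

\subsection{The time-symmetric case}
\begin{lma}\label{Ricci}
The metric $\bg$ is Ricci flat.
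\end{lma}

\begin{proof}
We work with $\bg$. Let $\phi$ be a smooth function, compactly supported in the interior, with $\int\phi>0$. We claim that there is a smooth vector field $V$ with $\la V,\nu\ra>0$ on the faces and $2\dv V\le\phi-c$. Take $Z$ from Lemma \ref{Z}, and a compactly supported $\phi_0\ge0$ with $\phi_0\ge\dv Z+1$. Choose $c>0$ so that $\int(\phi-c\phi_0)=0$. There is a compactly supported $V_0$ with $\dv V_0=\phi-c\phi_0$, and $V=\frac12(V_0+cZ)$ proves the claim.

If $\bar R\not\equiv0$, take $0\le\phi\le\bar R$. For small $t>0$ we get $e(tV)>0$ and $I(tV)>\mM(\mK)$. This contradicts Theorem \ref{general}, so $\bar R=0$.

If $\Ric\not\equiv0$, let $g_t=\bg-t\chi\Ric$, where $\chi\ge0$ is a compactly supported cut-off with $\chi\Ric\not\equiv0$. Then $R_{g_t}=t\phi+O(t^2)$ with $\int\phi=\int\chi|\Ric|^2>0$. For $(M,g_t,0)$ we again have $e(tV)>0$ and $I(tV)>\mM(\mK)$, a contradiction.
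\end{proof}

The map $x\mapsto(u(x),x)$ embeds $(M,g)$ isometrically in $(\R\times M,-dt^2+\bg)$, with second fundamental form $\Na^2u/W=k$. A Ricci flat 3-manifold is flat, so Theorem \ref{main3} is proved.

\begin{proof}[End of the proof of Theorem \ref{main}]
All quantities now refer to $\bg$. Let $F$ be a face, with its flat metric $\gamma$, and put $T=H\gamma-\Pi$. Since $\Ric=0$, the Gauss and Codazzi equations give $H^2=|\Pi|^2$ and $\dv_\gamma T=0$. As $H\ge0$, the tensor $T$ is positive semidefinite.

An edge $E\subset F$ is totally geodesic in both adjacent faces. So its second fundamental form in $M$ is orthogonal to both conormals, and therefore vanishes. If $\eta$ is the outward conormal of $F$ along $E$, then $T(\eta,\eta)=\tr_E\Pi=0$. Since $T\ge0$, this gives $T(\eta,\cdot)=0$. Let $x$ be a position vector field on the flat face $F$. Then
\[
(n-2)\int_FH=\int_F\tr T=\int_F\dv\big(T(x,\cdot)\big)=\int_{\p F}T(x,\eta)=0 .
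\]
Thus every face is totally geodesic, and $\alpha$ is constant on each edge. By Lemma \ref{flat}, $\alpha=\bar\alpha$ on the boundary of each edge, and hence everywhere. By Theorem \ref{WX}, $(M,\bg)$ is a convex Euclidean polytope. It has the same faces and dihedral angles as $P$, so it is congruent to $P$. Hence $(M,g,k)$ is a graph over $P$ in Minkowski space with boundary $\{0\}\times\p P$.

Conversely, the faces of such a graph have zero mean curvature vector and meet at the angles $\bar\alpha$. So both sides of \eqref{mainineq} vanish.
\end{proof}

\appendix
\section{Existence for Jang's Equation with Drift}\label{App}
We prove Lemma \ref{exist} by following the arguments for $X=0$ in \cite{SY} and \cite{E}.

\subsection{A priori estimates}
The maximum principle gives $\tau|u|\le\max|\tr_gk|$. Let $t$ be the distance to $\Sigma$, and let $w=\log\frac{t_0}{t_0-t}$ on $\{t<t_0\}$. Then
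\[
\pm\mathcal J(\pm w)=-H-\la X,\nu\ra\mp\tr_\Sigma k+O(t_0),
\]
which is negative for small $t_0$ by \eqref{strict}. So $|u|\le w$. This bounds $|du|$ on $\Sigma$, and gives $|u|\le1$ on $\{t\le t_0/2\}$.

Let $\mathbf n$ be the upward unit normal of the graph in $\Omega\times\R$, and let $f=1/W$ be its vertical component. By \eqref{Jang}, the mean curvature of the graph is $\tau u+\mathcal H(x,\mathbf n)$, where $\mathcal H$ is smooth. The Jacobi equation for vertical translations is
\[
\bar\Delta f+\big(|h|_{\bg}^2+\Ric(\mathbf n,\mathbf n)\big)f=-\la\bar\Na(\tau u+\mathcal H),\bar\Na u\ra_{\bg} .
\]
The vector $\bar\Na u$ has squared length $1-f^2$, and its horizontal part has length at most $f$. The derivative of $\mathbf n$ along it has length $|df|_{\bg}$. Hence
\begin{equation}\label{Jacobi}
\bar\Delta f\le C(f+|df|_{\bg})-\tau(1-f^2).
\end{equation}
At an interior minimum of $f$ we get $\tau(1-f^2)\le Cf$. So $|du|$ is bounded on $\Omega$ in terms of $\tau$.

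\subsection{Existence}
The estimates above are uniform when $k$ is replaced by $sk$ with $s\in[0,1]$. For $s=0$, the function $u=0$ is a solution. The linearised operator has zeroth order coefficient $-\tau<0$, so it is invertible. The standard $C^{1,\alpha}$ and Schauder estimates (\cite{GT}) and the method of continuity give a smooth solution for $s=1$.

\subsection{The interior gradient estimate}
We use Korevaar's argument, as in \cite{E} Lemma 2.1. Suppose that $|u|\le L$ on a coordinate ball of radius $r$ about $x_1$. Put
\[
\phi=\frac12-\frac{|x-x_1|^2}{r^2}+\frac{u-u(x_1)}{4L},\qquad\chi=e^{A\phi}-1 .
\]
Then $\chi/f$ has a positive interior maximum. At that point \eqref{Jacobi} gives $\bar\Delta\chi\le C(\chi+|d\chi|_{\bg})$. The graph has bounded mean curvature, so $|\bar\Delta\phi|\le C$, and hence $A^2|d\phi|_{\bg}^2\le C(A+1)$. On the other hand, $|d\phi|_{\bg}\ge\la d\phi,du\ra_{\bg}\ge(1-f^2)/(4L)-Cf$. For large $A$ these inequalities force $f\ge c$ at the maximum point. Therefore $W(x_1)\le C$. \qed

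\end{document}
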